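# Homological projective duality for all classical determinantal varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bernardara, Bolognesi and Faenzi proved homological projective duality (HPD) for the rank loci of general matrices. Rennemo and Segal proved it for skew-symmetric matrices of odd size. We prove it for the remaining classical families, in all ranks: symmetric matrices of any size, and skew-symmetric matrices of even size. All these cases follow from one criterion, which deduces HPD from a matrix factorization and two complementary bounds on degrees of syzygies.

## 1. Introduction

We work over $\mathbb C$. Let $W$ be a vector space of dimension $N$, and let $\mathbb P,\mathbb P'$ be the spaces of lines in $W,W^\vee$. Let $\iota:\mathcal H\to\mathbb P\times\mathbb P'$ be the incidence divisor, with projections $\pi,\pi'$. For a coherent sheaf of algebras $\mathcal A$, write $D(\mathcal A)$ for the bounded derived category of coherent right modules.

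Suppose $\mathcal A$ lives on $\mathbb P$ and has a Lefschetz decomposition
$$D(\mathcal A)=\langle \mathbf A_0,\mathbf A_1(1),\dots\rangle,\qquad \mathbf A_0\supset\mathbf A_1\supset\cdots.$$
Let $\mathbf N\subset D(\pi^*\mathcal A)$ be generated by the objects $\pi^*F(d)\otimes\pi'^*\mathcal O(t)$ with $d\ge1$, $F\in\mathbf A_d$, $t\in\mathbb Z$. Following [K1] and [K4, §2.4], a sheaf of algebras on $\mathbb P'$ is *HP dual* to $\mathcal A$ if a Fourier–Mukai kernel on $\mathcal H$ identifies its derived category with $\mathbf N^\perp$.

A *noncommutative resolution* of a variety $X$ will mean a coherent torsion-free $\mathcal O_X$-algebra of finite global dimension that is Azumaya on a dense open set. It is *untwisted* if it is the endomorphism algebra of a vector bundle on that set.

### Previous results

Let $X_s$ be the projective variety of symmetric, or skew-symmetric, $v\times v$ matrices of rank at most $s$. In the symmetric case with $s$ even, it has a double cover $\widetilde X_s$ given by the two rulings of a quadric of rank $s$.

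* **General matrices.** Bernardara, Bolognesi and Faenzi [BBF] proved HPD in all ranks.
* **Skew-symmetric matrices.** Kuznetsov [K3] treated $s=2$, $v\le7$, and conjectured HPD for all Pfaffian varieties. Rennemo and Segal [RS] proved this for odd $v$. For even $v$ they obtained partial results, including a window theorem.
* **Symmetric matrices.** Kuznetsov [K2] proved HPD for $s=1$. For $s=2$, Hosono and Takagi [HT] studied $v=4,5$, and Rennemo [R] described the derived categories of linear sections for all $v$. Hori–Knapp and Kuznetsov conjectured that, for $v-s$ odd, $X_s$ is HP dual to $\widetilde X_{v-s+1}$; see [T]. The general symmetric case is left for future work in [RS].

### Results

Put $\varepsilon=1$ in the symmetric case and $\varepsilon=-1$ in the skew case. Let $W$ be the corresponding space of $v\times v$ matrices, with $v\ge2$, so that $2N=v(v+\varepsilon)$. Identify $W^\vee$ with $W$ by the pairing $\sum_{a,b}M_{ab}M'_{ab}$.

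**Theorem 1.** *Let $1\le s,q\le v$ and $s+q\in\{v+\varepsilon,\ v+\varepsilon+1\}$. Let $X\to\mathbb P$ and $Y\to\mathbb P'$ be as in a row of the table, or in a row with its two sides interchanged. (The groups are used in the construction.)*

| type | $s$ | $q$ | $X$ | $Y$ | $G$ | $G'$ |
|---|---|---|---|---|---|---|
| skew | even | even | $X_s$ | $X_q$ | $Sp_s$ | $Sp_q$ |
| symmetric | even | even | $X_s$ | $\widetilde X_q$ | $O_s$ | $SO_q$ |
| symmetric | odd | even | $X_s$ | $\widetilde X_q$ | $SO_s$ | $O_q$ |
| symmetric | odd | odd | $X_s$ | $X_q$ | $SO_s$ | $SO_q$ |

*There are explicit noncommutative resolutions $\mathcal A$ of $X$ and $\mathcal B$ of $Y$, Azumaya over the loci of rank exactly $s$ and $q$, with the following properties.*

1. *$D(\mathcal A)$ has a full strong exceptional collection $\{P_i(d): i\in I,\ 0\le d<m_i\}$, with $m_i$ given by (6) below. The algebra $\mathcal B^{\rm op}$ is HP dual to $\mathcal A$ for the Lefschetz decomposition $\mathbf A_d=\langle P_i:m_i>d\rangle$.*
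2. *If $q$ is even, then $\mathcal A$ is untwisted and is a categorical resolution of $X$ in Kuznetsov's sense. In the skew case this resolution is weakly crepant. The same holds for $\mathcal B$ if $s$ is even.*
3. *If $s+q=v+\varepsilon$, then $\mathcal A$ and $\mathcal B$ are maximal Cohen–Macaulay, which is Van den Bergh's crepancy condition.*

The first row with $v$ odd is the case treated in [RS]. To my knowledge, the following are new outside the low-rank cases listed above.

* The first row with $v$ even gives HPD in the remaining half of the cases of Kuznetsov's Pfaffian conjecture.
* The second and third rows with $s+q=v+1$ prove the conjecture of Hori–Knapp and Kuznetsov. For odd $s$, a Brauer twist on the double cover must be allowed, as it must already for $s=1$.
* The other symmetric cases give dualities for $X_s$ with $v-s$ even, which that conjecture does not cover.

The dualities are with respect to the Lefschetz decompositions constructed here. For $\mathrm{Gr}(2,v)$, these use the same bundles and lengths as [K3], but different line bundle twists.

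Theorem 1 follows from a general criterion, Theorem 3. In §5 we show that the criterion also contains the duality theorem of [BBF].

**Corollary 2.** *Let $L\subset W^\vee$ be a general subspace of dimension $c$, with $0<c<N$. The categories of perfect complexes over $\mathcal A|_{\mathbb P(L^\perp)}$ and $\mathcal B^{\rm op}|_{\mathbb P(L)}$ have a common admissible subcategory. Its complements are generated by exceptional collections of lengths $\sum_i\max(m_i-c,0)$ and $\sum_i\max(c-m_i,0)$ respectively. If $s+q=v+\varepsilon$ and $c=sv/2$, the two categories are equivalent.*

*Proof.* We apply the main theorem of HPD [K1], in the noncommutative form of [P]. It applies to a smooth proper Lefschetz category over $\mathbb P$ of length less than $N$. It says that the two derived linear sections have a common component, with complements formed by the blocks $\mathbf A_d$ for $d\ge c$, and by dual blocks $\mathbf B_k$ for $k\ge N-c$. The block $\mathbf B_k$ is glued from the complements of $\mathbf A_{d+1}$ in $\mathbf A_d$ for $d\le N-2-k$.

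In our case $\mathbf B_k$ therefore has a full exceptional collection of length $\#\{i:N-m_i>k\}$, which gives the counts. For general $L$, derived and ordinary restrictions agree. In the last assertion, (6) gives $m_i=sv/2$ for all $i$. ∎

**Sources of ideas.** The pairs of groups come from Hori's duality [H] and skew Howe duality [Ho]. Resolutions by algebras of covariants are due to Špenko and Van den Bergh [SV]. Our kernel generalizes the Clifford kernel of [K2]. A different criterion for HPD, for blocks with two objects, appears in [K5].

## 2. A criterion for HPD

Let $R=\operatorname{Sym}W^\vee$ and $R'=\operatorname{Sym}W$. Choose dual bases $a_\alpha\in W^\vee$ and $b_\alpha\in W$, and put $w=\sum a_\alpha\otimes b_\alpha$.

Let $A=\bigoplus_{d\ge0}A_d$ be a graded $R$-algebra and $B=\bigoplus_{d\ge0}B_d$ a graded $R'$-algebra, both finite as modules. Fix complete sets of orthogonal idempotents $e_i\in A_0$ and $f_i\in B_0$, indexed by the same finite set $I$. Fix integers $n_i$ and $m_i$ with $0<m_i<N$. Consider the following conditions.

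**(H1)** The space $e_iA_0e_i$ is one-dimensional. For $j\ne i$, we have $e_jA_0e_i=0$ unless $n_j>n_i$. The same holds for $B$.

**(H2)** The element $w$ is a nonzerodivisor on $A\otimes B$, and there is an element
$$\delta\in\bigoplus_{2d+n_j-n_i=1}e_jA_de_i\otimes f_jB_df_i
\qquad\text{with}\qquad\delta^2=w\sum_i e_i\otimes f_i .$$

**(H3)** $\operatorname{Tor}^R_*(Ae_i,\mathbb C)$ lies in internal degrees $\le N-m_i$, and $\operatorname{Tor}^{R'}_*(f_iB,\mathbb C)$ lies in internal degrees $\le m_i$.

The part $\delta_0$ of $\delta$ with $d=0$ squares to zero. Left multiplication by $\delta_0$ makes
$$E_i=\bigoplus_j e_jA_0\otimes f_jB_0f_i$$
a complex of right $A_0$-modules, with the $j$-th summand in degree $n_j$.

**(H4)** $\operatorname{Hom}_{A_0}(E_i,e_jA_0)$ is acyclic for $j\neq i$.

Let $\mathcal A,\mathcal B$ be the sheaves on $\mathbb P,\mathbb P'$ associated with $A,B$. Put $P_i=e_i\mathcal A$ and $F_i=E_i\otimes_{A_0}\mathcal A$.

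**Theorem 3.** *Assume (H1)–(H3). Then $\mathcal A$ and $\mathcal B$ have finite global dimension, and $\{P_i(d):0\le d<m_i\}$ is a full strong exceptional collection in $D(\mathcal A)$. If (H4) also holds, then $\mathcal B^{\rm op}$ is HP dual to $\mathcal A$ for the decomposition $\mathbf A_d=\langle P_i:m_i>d\rangle$.*

*Proof.* Steps 1 and 2 do not use (H4).

**Step 1: exceptionality.** By (H3), the minimal free resolution of $Ae_i$ involves only modules $R(-u)$ with $u\le N-m_i$. Since $R\Gamma(\mathbb P,\mathcal O(k))=R_k$ for $k>-N$, we get
$$\operatorname{RHom}(P_i,P_j(d))=e_jA_de_i\qquad\text{for }d>-m_i. \tag{1}$$
So the collection, ordered first by $d$ and then by $n_i$, is strong exceptional.

**Step 2: fullness.** On $\Lambda^\bullet W$, let $\theta_\alpha$ be exterior multiplication by the $\alpha$-th basis vector, and let $\partial_\alpha$ be the dual contraction. Put $K=B\otimes\Lambda^\bullet W$, with $B_k\otimes\Lambda^pW$ in internal degree $k+p$. With the differential $\sum b_\alpha\partial_\alpha$, it computes $\operatorname{Tor}^{R'}(B,\mathbb C)$. Define
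$$\mathcal K_i=\bigoplus_{j,\ d\ge0}P_j(d)\otimes(f_jKf_i)_d,\qquad
D_0=\delta+\eta\sum_\alpha(b_\alpha\partial_\alpha-a_\alpha\theta_\alpha).$$
Here $\eta=(-1)^{n_j}$ on the $j$-th summand, and the part of exterior degree $p$ has cohomological degree $n_j+2d-p$.

The two terms of $D_0$ anticommute, because $\delta$ changes the parity of $n_j$. Their squares are $w$ and $-w$. Thus $D_0^2=0$. The anticommutator of $D_0$ with $\eta\partial_\alpha$ is $-a_\alpha$. So $\mathcal K_i$ is contractible on each open set $\{a_\alpha\ne0\}$, and hence **$\mathcal K_i$ is acyclic**.

Let $\mathcal K_i^{\ge c}$ be the subcomplex where $d\ge c$. Filter it by $d$ and then by $n_j$. This filtration is finite in each cohomological degree. Its graded pieces are sums of the Koszul complexes $P_j(d)\otimes(f_jKf_i)_d$, and almost all of these are acyclic. Therefore
$$\mathcal K_i^{\ge c}\in\big\langle P_j(d):\ d\ge c,\ \operatorname{Tor}^{R'}_*(f_jBf_i,\mathbb C)_d\ne0\big\rangle
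\subset\langle P_j(d):c\le d\le m_j\rangle. \tag{2}$$
Since $\mathcal K_i/\mathcal K_i^{\ge1}=F_i$, acyclicity gives
$$F_i\cong\mathcal K_i^{\ge1}[1]. \tag{3}$$

By (H1), $F_i$ consists of one copy of $P_i$ and of copies of $P_j$ with $n_j>n_i$. So the $F_i$ generate $\mathbf A_0$.

Let $\mathbf T$ be the subcategory generated by our collection. By (2) and (3), $\mathbf A_0(-1)\subset\mathbf T$, and hence $\mathbf T(-1)\subset\mathbf T$. Thus $\mathcal A(-t)\in\mathbf T$ for all $t\ge0$, which forces $\mathbf T^\perp=0$. As $\mathbf T$ is generated by an exceptional collection of perfect objects, $\mathbf T=D(\mathcal A)$.

The endomorphism algebra of the collection is directed, so it has finite global dimension $g$. Every coherent $\mathcal A$-module is therefore quasi-isomorphic to a bounded complex of sums of the $P_i(d)$ in degrees $\ge-g$. So $\mathcal A$ has finite global dimension.

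Conditions (H1)–(H3) are preserved on replacing $(A,B,n_i,m_i)$ by $(B^{\rm op},A^{\rm op},-n_i,N-m_i)$. Hence $\mathcal B$ also has finite global dimension. Moreover, the left modules $\mathcal Bf_i(t)$ with $0\le t<N-m_i$ form a full exceptional collection in $D(\mathcal B^{\rm op})$.

**Step 3: the kernel.** On $\mathbb P\times\mathbb P'$ put
$$Z_d=\bigoplus_jP_j(d)\boxtimes f_j\mathcal B(d),\qquad Z_{\ge c}=\bigoplus_{d\ge c}Z_d,$$
with the summand $(j,d)$ in degree $n_j+2d$. On $Z_{\ge0}$, the operator $\delta$ has degree one, and $\delta^2=w$ is injective. If $\delta z=wz'$, then $z=\delta z'$. So the complex $Z_{\ge0}/wZ_{\ge0}$ is acyclic. It is an extension of $(Z_0,\delta_0)$ by $Z_{\ge1}|_{\mathcal H}$.

Define
$$\mathcal E=Z_{\ge1}|_{\mathcal H}[1],\qquad
\Phi:D(\mathcal B^{\rm op})\to D(\pi^*\mathcal A),\quad \Phi(M)=\mathcal E\otimes^L_{\pi'^*\mathcal B}\pi'^*M .$$
The connecting map is an isomorphism $Z_0\cong\iota_*\mathcal E$ in the derived category of $\mathcal A\boxtimes\mathcal B$-modules. So $\mathcal E$ has bounded coherent cohomology, and
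$$\iota_*\Phi(M)\cong\Big(\bigoplus_jP_j\boxtimes f_jM[-n_j],\ \delta_0\Big). \tag{4}$$
By adjunction and (1), $\Phi$ takes values in $\mathbf N^\perp$. It commutes with twisting by $\mathcal O_{\mathbb P'}(1)$.

Evaluation of sections $f_jB_0f_i\otimes\mathcal O\to f_j\mathcal Bf_i$, followed by the connecting map, gives a morphism
$$\varphi_i:\pi^*F_i\longrightarrow Z_0f_i|_{\mathcal H}\longrightarrow\mathcal Ef_i=\Phi(\mathcal Bf_i).$$

**Step 4: the cone of $\varphi_i$ lies in $\mathbf N$.** Write $p_\alpha$ for $b_\alpha$ regarded as a section of $\mathcal O_{\mathbb P'}(1)$. For $c=0,1$ define
$$\mathcal T_{\ge c}=\bigoplus_{j,\ d\ge c,\ t\le d}\pi^*P_j(d)\otimes\pi'^*\mathcal O(t)\otimes(f_jKf_i)_{d-t},
\qquad D=D_0-\eta\sum_\alpha p_\alpha\partial_\alpha,$$
again with cohomological degree $n_j+2d-p$. Then $D^2=\sum a_\alpha p_\alpha$, which is zero on $\mathcal H$. The operator $D_0$ preserves $t$, and the other term raises $t$ by one.

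The Koszul complex of $R'\otimes B$ on the regular sequence $b_\alpha-p_\alpha$ resolves $B$. Sheafifying gives a bounded resolution
$$\bigoplus_t\mathcal O(t)\otimes(f_jKf_i)_{d-t}\longrightarrow f_j\mathcal Bf_i(d).$$
It stays exact after taking the external product with $P_j(d)$ and restricting to $\mathcal H$, because the equation of $\mathcal H$ is a nonzerodivisor on every term. The augmentations form a chain map
$$\mathcal T_{\ge c}\to Z_{\ge c}f_i|_{\mathcal H}.$$
Filtering by $d$ and $n_j$ as before shows that this is a quasi-isomorphism.

Now filter by $t$. Up to shift, the $t$-th graded piece of $\mathcal T_{\ge c}$ is
$$\pi^*\big(\mathcal K_i^{\ge c-t}(t)\big)\otimes\pi'^*\mathcal O(t). \tag{5}$$
Let $\mathcal S_{\ge c}\subset\mathcal T_{\ge c}$ be the subcomplex where $t\ge0$. Its filtration is finite in each cohomological degree, because $0\le t\le d$. For $c=0$ and $t\ge0$ we have $\mathcal K_i^{\ge -t}=\mathcal K_i$, so (5) is acyclic. Thus $\mathcal S_{\ge0}$ is acyclic.

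The quotient $\mathcal S_{\ge0}/\mathcal S_{\ge1}$ is the part with $d=t=0$, which is $\pi^*F_i$. Hence $\pi^*F_i\cong\mathcal S_{\ge1}[1]$. By naturality of connecting maps under the augmentation, $\varphi_i$ is identified with the inclusion
$$\mathcal S_{\ge1}[1]\to\mathcal T_{\ge1}[1].$$

The quotient $\mathcal T_{\ge1}/\mathcal S_{\ge1}$ is an increasing union of subcomplexes whose successive quotients are (5) with $c=1$ and $t=-1,-2,\dots$. By (2),
$$\mathcal K_i^{\ge1-t}(t)\in\langle P_j(d):1\le d\le m_j+t\rangle.$$
For $t<0$ these pieces therefore lie in $\mathbf N$, and they are acyclic for $t\ll0$. So the cone of $\varphi_i$ lies in $\mathbf N$.

**Step 5: $\Phi$ is fully faithful.** Consider the maps
$$\operatorname{RHom}(\mathcal Bf_i,M)\xrightarrow{\ \Phi\ }\operatorname{RHom}(\Phi(\mathcal Bf_i),\Phi M)\xrightarrow{\ \varphi_i^*\ }\operatorname{RHom}(\pi^*F_i,\Phi M).$$
The second is an isomorphism by Step 4. The first space is $R\Gamma(\mathbb P',f_iM)$. By adjunction, (1) and (4), the last space is the hypercohomology on $\mathbb P'$ of
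$$\operatorname{Hom}_{A_0}\Big(E_i,\ \big(\textstyle\bigoplus_je_jA_0\otimes f_jM[-n_j],\ \delta_0\big)\Big).$$
The composite is induced by sending a local section $y$ of $f_iM$ to the map $x\otimes b\mapsto x\otimes by$.

Take the component of a homomorphism from $e_iA_0\otimes f_i$ to $e_iA_0\otimes f_iM$. By (H1), this defines a chain map from the displayed complex to $f_iM$. It is a quasi-isomorphism: in the filtration by $n_j$, the pieces with $j\ne i$ are acyclic by (H4), and the piece with $j=i$ is $f_iM$ by (H1). It sends the image of $y$ back to $y$.

So the composite is an isomorphism, and hence so is the first map. The twists of the $\mathcal Bf_i$ generate $D(\mathcal B^{\rm op})$, so $\Phi$ is fully faithful.

**Step 6: the image is $\mathbf N^\perp$.** The image is generated by an exceptional collection. It therefore suffices to show that an object $C\in\mathbf N^\perp$ right orthogonal to the image is zero.

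By Step 4, $C$ is right orthogonal to all $\pi^*F_i\otimes\pi'^*\mathcal O(t)$. The $F_i$ generate $\mathbf A_0$, so $\iota_*C$ is right orthogonal to $P_j(d)\boxtimes\mathcal O(t)$ for $0\le d<m_j$ and all $t$. By Step 2, this holds for all $d$ and $t$. Hence $C=0$. ∎

## 3. A degree bound for modules of covariants

Let $S$ be an $s$-dimensional space with a nondegenerate $\varepsilon$-symmetric form. Let $G$ be $O(S)$, $SO(S)$ or $Sp(S)$. The Gram matrix
$$\mu:S^v\to W,\qquad \mu(x)_{ab}=(x_a,x_b),$$
makes $\mathbb C[S^v]$ an $R$-algebra. By the first fundamental theorem of invariant theory, $R$ surjects onto the invariants of the full isometry group. So, for any finite-dimensional representation $\rho$ of $G$, the module of covariants
$$M(\rho)=(\mathbb C[S^v]\otimes\rho)^G$$
is finite over $R$. In this section, degrees are polynomial degrees in $x$, so the generators of $R$ have degree two.

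Call $h\in\operatorname{Lie}G$ *elementary* if it is diagonalizable on $S$ with eigenvalues $1,-1,0,\dots,0$. The *width* of a representation is the largest eigenvalue of an elementary element on it. For $s=1$ the width is defined to be zero. Since $-h$ is also elementary, the width bounds the absolute values of these eigenvalues.

The next lemma is closely related to results of [SSW] and [VdB]. We give a direct proof.

**Lemma 4.** *Let $c\ge v-s+\varepsilon$ be an integer, and suppose $\rho$ has width at most $c$.*

*(a) $\operatorname{Tor}^R_*(M(\rho),\mathbb C)$ has degree at most $c$ in each vector $x_a$. In particular, it has total degree at most $cv$.*

*(b) If $c=v-s+\varepsilon$, then $M(\rho)$ is maximal Cohen–Macaulay on the cone over $X_s$.*

*Proof.* (a) Passing to the identity component only adds direct summands, so assume $G$ is connected. The Tor groups are the homology of $(\mathrm{Kos}\otimes\rho)^G$, where $\mathrm{Kos}$ is the Koszul complex of $\mathbb C[S^v]$ on the $N$ coordinates of $\mu$. We show that its part of degree $d>c$ in $x_1$ is acyclic.

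Regard $x_1$ as a homogeneous coordinate on $\mathbb P(S)$. The same equations define a Koszul complex $\mathcal G$ on $\mathbb P(S)\times S^{v-1}$. The equations involving $x_1$ are $v-1$ linear forms and, if $\varepsilon=1$, one quadric. So the terms of $\mathcal G(d)$ are sums of $\mathcal O(d-u)$ with $u\le v+\varepsilon$.

Since $d-u>-s$, the cohomology of $\mathcal O(d-u)$ on $\mathbb P(S)$ is just $\operatorname{Sym}^{d-u}S^\vee$, in degree zero. Thus the degree $d$ part of $\mathrm{Kos}$ is $R\Gamma(\mathcal G(d))$.

The equations involving $x_1$ form a regular sequence cutting out
$$\Sigma=\{(L,x_2,\dots,x_v):\ L\text{ an isotropic line},\ x_a\in L^\perp\}.$$
So $\mathcal G(d)$ is equivariantly quasi-isomorphic to a bounded complex of sums of copies of $\mathcal O_\Sigma(d)$. It suffices to show that
$$(H^*(\Sigma,\mathcal O(d))\otimes\rho)^G=0.$$

If $s=1$, then $\Sigma$ is empty. Otherwise the isotropic lines form one closed orbit $G/P$, or two when $G=SO_2$. Let $P$ be the stabilizer of $L$, with nilradical $\mathfrak u$. The contribution of this orbit is
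$$H^*(P,F)=H^*(\mathfrak u,F)^{\rm Levi},\qquad
F=\rho\otimes L^{-d}\otimes\big(\operatorname{Sym}(L^\perp)^\vee\big)^{\otimes(v-1)}.$$
Choose an elementary $h$ in the Levi subalgebra acting by $-1$ on $L$. Its eigenvalues are positive on $\mathfrak u^\vee$, nonnegative on $(L^\perp)^\vee$, and at least $-c$ on $\rho$. It acts by $d$ on $L^{-d}$. So all its eigenvalues on the cochain complex $\Lambda^\bullet\mathfrak u^\vee\otimes F$ are at least $d-c>0$. There are no Levi invariants, which proves (a).

(b) As a representation of $GL_v$, the group $\operatorname{Tor}_p$ is a subquotient of $\Lambda^pW^\vee\otimes M(\rho)$, and both factors are polynomial representations. Suppose $\operatorname{Tor}_p\ne0$ with $p>0$. By (a) and the Littlewood–Richardson rule, $\Lambda^pW^\vee$ contains a Schur module whose partition $\nu$ has $\nu_1\le c$.

The constituents of $\Lambda^p(\operatorname{Sym}^2)$ and of $\Lambda^p(\Lambda^2)$ are indexed by the strict partitions $k_1>k_2>\cdots$ of $p$. They have $\nu_1=k_1+1$ and $\nu_1=k_1$ respectively [M, I.5, Ex. 9]. Hence
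$$p\le k_1(k_1+1)/2\le c(c-\varepsilon)/2=\operatorname{codim}X_s.$$
The Auslander–Buchsbaum formula now gives (b). ∎

## 4. Proof of Theorem 1

### 4.1 Spinors

Let $S,Q$ be nondegenerate $\varepsilon$-symmetric spaces of dimensions $s,q$, with groups $G,G'$ as in the table. Then $S\otimes Q$ is a quadratic space. Let $\Delta$ be a simple module over its Clifford algebra $\mathrm{Cl}$, with Clifford multiplication $\gamma$ satisfying $\gamma(z)^2=(z,z)$.

If $s$ and $q$ are both even, let $\Delta_{-1},\Delta_0$ be the two half-spin summands of $\Delta$. Otherwise let both be copies of $\Delta$. In either case we regard $\gamma(z)$ as an operator on $\Delta_{-1}\oplus\Delta_0$ interchanging the summands.

The group
$$\widetilde G=\{(g,u)\in G\times GL(\Delta):\ u\gamma(z)u^{-1}=\gamma(gz)\text{ for all }z\}$$
is a central extension of $G$ by $\mathbb C^*$. Define $\widetilde G'$ in the same way. The Lie algebras of $G$ and $G'$ lift to these extensions by the spin representation, so widths of subrepresentations of $\Delta$ are defined.

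**Lemma 5** (skew Howe duality). *The groups $\widetilde G,\widetilde G'$ commute on $\Delta$, and for $n=-1,0$,*
$$\Delta_n=\bigoplus_{i\in I_n}\sigma_i\otimes\tau_i .$$
*For fixed $n$, the $\sigma_i$ are pairwise nonisomorphic irreducible representations of $\widetilde G$, and likewise the $\tau_i$ for $\widetilde G'$.*

*Proof.* After interchanging the sides if necessary, $G$ is connected, and either $sq$ is odd, or $sq$ is even and $G'=\operatorname{Isom}(Q)$. In both cases
$$\operatorname{End}(\Delta)^{G'}=\mathrm{Cl}^{\operatorname{Isom}(Q)}.$$
Indeed, $\operatorname{End}\Delta=\mathrm{Cl}$ when $sq$ is even. When $sq$ is odd, $\operatorname{End}\Delta=\mathrm{Cl}^{\rm even}$ and $O(Q)=SO(Q)\times\{\pm1\}$.

By the first fundamental theorem for tensors, the $\operatorname{Isom}(Q)$-invariants in $\operatorname{gr}\mathrm{Cl}=\Lambda^\bullet(S\otimes Q)$ are generated in degree two. The invariants of degree two are $\operatorname{Lie}G\subset\mathfrak{so}(S\otimes Q)$. So the commutant of $\widetilde G'$ is generated by $\operatorname{Lie}G$, and equals the span of $\widetilde G$. The double commutant theorem decomposes $\Delta$ as claimed.

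If $s,q$ are even, then $G\times G'$ acts through $SO(S\otimes Q)$. Each half-spin module is then a subrepresentation, hence a sum of some of these summands. ∎

Put $I=I_{-1}\sqcup I_0$, and $n_i=n$ for $i\in I_n$.

An elementary $h\in\operatorname{Lie}G$ has eigenvalues $\frac12(\pm1\pm\dots\pm1)$ on $\Delta$, with $q$ terms. So the width of $\sigma_i$ is either $q/2$ or at most $q/2-1$. Similarly, the width of $\tau_i$ is either $s/2$ or at most $s/2-1$. (If $s=1$ or $q=1$, we use only the bounds $q/2$ and $s/2$.)

**Lemma 6.** *Suppose $s,q\ge2$. If $\sigma_i$ has width $q/2$, then $\tau_i$ has width at most $s/2-1$.*

*Proof.* Let $h,h'$ be elementary for $G,G'$. The positive eigenvalues of $h+h'$ on $S\otimes Q$ are $2$, once, and $1$, with multiplicity $s+q-4$. Its largest eigenvalue on $\Delta$ is half their sum, namely $(s+q)/2-1$. So the two widths add up to at most this number. ∎

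### 4.2 The algebras and the duality

The central $\mathbb C^*$ acts trivially on $\operatorname{Hom}(\sigma_i,\sigma_j)$, so this is a representation of $G$. For $d\ge0$ define
$$e_jA_de_i=\big(\mathbb C[S^v]_{2d+n_j-n_i}\otimes\operatorname{Hom}(\sigma_i,\sigma_j)\big)^G,$$
$$f_jB_df_i=\big(\mathbb C[Q^v]_{2d+n_j-n_i}\otimes\operatorname{Hom}(\tau_i,\tau_j)\big)^{G'}.$$
Multiplication is composition, and $R,R'$ act through the Gram maps. Each $e_jAe_i$ is the even or the odd part of $M(\operatorname{Hom}(\sigma_i,\sigma_j))$. So $A$ is finite over $R$, and likewise $B$ over $R'$. Set
$$\ell_i=\begin{cases}(s-1)v&\text{if }s+q=v+\varepsilon+1\text{ and }\sigma_i\text{ has width }q/2,\\ sv&\text{otherwise,}\end{cases}
\qquad m_i=\Big\lfloor\frac{\ell_i-n_i}2\Big\rfloor. \tag{6}$$
Note that $s,q\ge2$ when $s+q=v+\varepsilon+1$. In all cases $2\le\ell_i\le2N-2$, so $0<m_i<N$. We now check the four conditions.

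**(H1)** follows from Lemma 5 and Schur's lemma.

**(H2).** For $(x,y)\in S^v\times Q^v$ put
$$\delta(x,y)=\gamma\Big(\sum_ax_a\otimes y_a\Big).$$
This is $G\times G'$-equivariant, is linear in each of $x$ and $y$, and interchanges $\Delta_{-1}$ and $\Delta_0$. So it lies in the space required by (H2). Its square is
$$\sum_{a,b}(x_a,x_b)(y_a,y_b)=w$$
times the identity. Finally, $A\otimes B$ consists of matrix-valued polynomials, on which $w$ acts as a nonzero scalar polynomial. So $w$ is a nonzerodivisor.

**(H3).** We claim that
$$\operatorname{Tor}^R_*(e_jAe_i,\mathbb C)_d\ne0\ \Longrightarrow\ 2d+n_j-n_i\le2N-\ell_i, \tag{7}$$
$$\operatorname{Tor}^{R'}_*(f_jBf_i,\mathbb C)_d\ne0\ \Longrightarrow\ 2d+n_j-n_i\le\ell_j. \tag{8}$$
The quantity $2d+n_j-n_i$ is the polynomial degree. The width of a Hom of two representations is at most the sum of their widths, so we can apply Lemma 4(a).

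If $s+q=v+\varepsilon$, then $\ell_j=sv$ and $2N-\ell_i=qv$. Take $c=q$ for (7) and $c=s$ for (8).

If $s+q=v+\varepsilon+1$, then $2N=(s+q-1)v$, and the lemma requires $c\ge q-1$ for $S$ and $c\ge s-1$ for $Q$.

* For (7): if $\sigma_i$ has width $q/2$, take $c=q$. Otherwise take $c=q-1$. In both cases $cv=2N-\ell_i$.
* For (8): if $\sigma_j$ has width $q/2$, Lemma 6 allows $c=s-1$. Otherwise take $c=s$. In both cases $cv=\ell_j$.

This proves the claim. Since $n_j\ge-1$, (7) gives $2d\le2N-2m_i+1$, so $d\le N-m_i$. Since $n_i\le0$, (8) gives $d\le m_j$. This is (H3).

**(H4).** Let $j\neq i$. If $n_j\le n_i$, the complex in (H4) is zero by (H1). So let $n_i=-1$ and $n_j=0$. We may use (1)–(3), which need only (H1)–(H3). By (1), the complex computes $\operatorname{RHom}(F_i,P_j)$.

By (2), (3) and (8), $F_i$ lies in the category generated by the $P_k(d)$ with $d\ge1$ and
$$2d+n_k+1\le\ell_k.$$
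By (7), $e_jAe_k$ is resolved by modules $R(-u)$ with $u\ge0$ and
$$2u-n_k\le2N-\ell_k.$$
Adding these inequalities gives $0<u+d<N$. So each $\mathcal O(-u-d)$ is acyclic, and $\operatorname{RHom}(P_k(d),P_j)=0$. This proves (H4).

Theorem 3 now gives part 1 of Theorem 1, and shows that $\mathcal A$ and $\mathcal B$ have finite global dimension.

### 4.3 The algebras are resolutions of $X$ and $Y$

We treat $\mathcal A$ in all rows, including the interchanged ones. The statements for $\mathcal B$ then follow by symmetry.

Let $T=\bigoplus_{i\in I}\sigma_i$, and let a further factor $\mathbb C^*$ act by scaling on $S$ and with weight $n_i$ on $\sigma_i$. The sections of $\mathcal A$ over an open set $U\subset\mathbb P$ are the $G\times\mathbb C^*$-equivariant maps from the preimage of $U$ in $S^v$ to $\operatorname{End}T$.

The kernel of $G\times\mathbb C^*\to GL(S)$ is trivial for odd $s$. For even $s$ it is generated by $\kappa=(-1,-1)$. In that case $-1\in G$ lifts to the involution of $\Delta$ whose eigenspaces are the half-spin modules. This gives a lift of $\kappa$ to an involution of $T$.

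* If $s$ is odd, put $(H,T^+)=(G,T)$.
* If $s$ and $q$ are even, the lift of $\kappa$ is a scalar on $T$. Again put $(H,T^+)=(G,T)$.
* If $s$ is even and $q$ is odd, then $G=O(S)$. Let $T^\pm$ be the eigenspaces of the lift of $\kappa$. Equivariant maps take values in $\operatorname{End}T^+\times\operatorname{End}T^-$. A reflection of $S$ has determinant $-1$ on $S\otimes Q$, so it interchanges the two factors. Put $H=SO(S)$.

In each case $\mathcal A$ is the sheaf of $H\times\mathbb C^*$-equivariant maps to $\operatorname{End}T^+$, and the action on $\operatorname{End}T^+$ factors through $H\cdot\mathbb C^*\subset GL(S)$. Thus $\mathcal A$ is a torsion-free algebra on
$$\operatorname{Proj}\bigoplus_d\mathbb C[S^v]_{2d}^H.$$
This variety is $\widetilde X_s$ if $s$ is even and $H=SO(S)$, and is $X_s$ otherwise. So it is the variety $X$ of the table.

The preimage of the rank $s$ locus $X^\circ\subset X$ consists of the tuples spanning $S$. It is a principal $H\cdot\mathbb C^*$-bundle over $X^\circ$. By descent, $\mathcal A$ is Azumaya on $X^\circ$. Hence it is a noncommutative resolution of $X$.

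*Part 3.* If $s+q=v+\varepsilon$, every $\operatorname{Hom}(\sigma_i,\sigma_j)$ has width at most $q=v-s+\varepsilon$. Apply Lemma 4(b).

*Part 2.* Let $q$ be even, and let $Q_+\subset Q$ be maximal isotropic. The model $\Delta=\Lambda^\bullet(S\otimes Q_+)$ splits the extension $\widetilde G$. So $T$ is a linear representation of $G\times\mathbb C^*$. After a twist by a character of $\mathbb C^*$, the element $\kappa$, if present, acts trivially. Then $T$ descends to a vector bundle on $X^\circ$, so $\mathcal A$ is untwisted.

The trivial representation $\Lambda^0$ is one of the $\sigma_i$. Its idempotent $e$ satisfies $e\mathcal Ae=\mathcal O_X$. The functor
$$\operatorname{Perf}(X)\to D(\mathcal A),\qquad F\mapsto F\otimes e\mathcal A,$$
is left adjoint to $M\mapsto Me$, and their composite is the identity of $\operatorname{Perf}(X)$. This is a categorical resolution in the sense of [K4].

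Weak crepancy means that the same functor is also right adjoint to $M\mapsto Me$. This amounts to
$$R\mathcal Hom_X(\mathcal Ae,\mathcal O_X)\cong e\mathcal A.$$
In the skew case, $X$ is normal and Gorenstein, and $q/2\le q-1\le v-s+\varepsilon$. So $\mathcal Ae$ and $e\mathcal A$ are maximal Cohen–Macaulay by Lemma 4(b). The higher Ext sheaves therefore vanish. The map $e\mathcal A\to(\mathcal Ae)^\vee$ given by multiplication is a map of reflexive sheaves and is an isomorphism on $X^\circ$. The complement of $X^\circ$ has codimension at least two, so the map is an isomorphism.

This completes the proof of Theorem 1. ∎

## 5. General matrices

Finally we check that Theorem 3 contains the duality theorem of [BBF].

Let $U,V$ have dimensions $u,v$, let $0<r<u$, and put $W^\vee=U\otimes V$. Let $0\to\mathcal U\to U\otimes\mathcal O\to\mathcal Q\to0$ be the tautological sequence on the Grassmannian $\mathbb G$ of rank $r$ quotients. The Springer resolutions of the loci of rank at most $r$ and at most $u-r$ (for $u\le v$) are
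$$\mathcal X=\operatorname{Proj}_{\mathbb G}\operatorname{Sym}(V\otimes\mathcal Q),\qquad
\mathcal Y=\operatorname{Proj}_{\mathbb G}\operatorname{Sym}(V^\vee\otimes\mathcal U^\vee).$$

Let $I$ be the set of partitions in an $r\times(u-r)$ rectangle, with $n_\lambda=-|\lambda|$ and $m_\lambda=rv$. Put $T=\bigoplus\Sigma^\lambda\mathcal Q^\vee$ and $T'=\bigoplus\Sigma^{\lambda'}\mathcal U$, where $\Sigma$ denotes Schur functors and $\lambda'$ is the transpose partition. Define
$$A_d=\operatorname{Hom}_{\mathcal X}(T,T(d)),\qquad B_d=\operatorname{Hom}_{\mathcal Y}(T',T'(d)).$$

**(H1)** holds because the summands of $T$ and of $T'$ are Kapranov's strong exceptional collections [Ka].

**(H2).** On $\mathcal X\times\mathcal Y$ there are tautological sections $z$ of $\mathcal Q\boxtimes\mathcal U^\vee$ and $z'$ of $\mathcal Q^\vee(1)\boxtimes\mathcal U(1)$, with $\langle z,z'\rangle=w\neq0$. Let $\delta$ be contraction with $z$ plus exterior multiplication by $z'$ on
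$$\Lambda^\bullet(\mathcal Q^\vee\boxtimes\mathcal U)=\bigoplus_\lambda\Sigma^\lambda\mathcal Q^\vee\boxtimes\Sigma^{\lambda'}\mathcal U.$$
Then $\delta^2=w$, and $w$ is a nonzerodivisor because $\mathcal X\times\mathcal Y$ is integral.

**(H3).** The bundle $\mathcal End(T)\otimes\operatorname{Sym}(V\otimes\mathcal Q)$ is a sum of bundles $\Sigma^\alpha\mathcal Q$ with $\alpha_r\ge r-u$. By Bott's theorem it has no higher cohomology. The Koszul resolution of $\operatorname{Sym}(V\otimes\mathcal Q)$ has terms $\Lambda^p(V\otimes\mathcal U)\otimes R(-p)$. So $A\otimes_R^L\mathbb C$ lies in internal degrees at most $(u-r)v=N-rv$. The same argument gives the bound $rv$ for $B$.

**(H4).** The differential $\delta_0$ gives Kapranov's resolution of the diagonal of $\mathbb G$. So $E_\lambda$ corresponds to the bundle $(\Sigma^{\lambda'}\mathcal U)^\vee$, and (H4) is his vanishing
$$H^*(\mathbb G,\Sigma^{\lambda'}\mathcal U\otimes\Sigma^\mu\mathcal Q^\vee)=0\qquad\text{for }\mu\ne\lambda.$$

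The derived pushforward of $\mathcal Hom(T,-)$ to $\mathbb P$ takes the full exceptional collection $\{\Sigma^\lambda\mathcal Q^\vee(d):0\le d<rv\}$ on $\mathcal X$ to $\{P_\lambda(d)\}$. It preserves morphisms by (1). So $D^b(\mathcal X)\simeq D(\mathcal A)$ linearly over $\mathbb P$. Likewise, the pushforward of $T'\otimes-$ gives $D^b(\mathcal Y)\simeq D(\mathcal B^{\rm op})$ over $\mathbb P'$.

Theorem 3 therefore says that $\mathcal X$ and $\mathcal Y$ are HP dual for the rectangular decomposition with $rv$ blocks $D^b(\mathbb G)$. This is the duality of [BBF].
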